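\documentclass[12pt,english,a4paper]{smfart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Kalg}{\overline{K}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}


\title[Rigidity and reconstruction for Galois representations]{Rigidity and reconstruction \\ for mod $p$ Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
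Let $K$ be a number field and let $p$ be a prime. We show that $K$ is determined by the category of $\FF_p$-representations of its absolute Galois group $G_K$, with no tensor product and no fibre functor. We deduce this from a rigidity theorem: an equivalence with the category of representations of an arbitrary profinite group comes from a group isomorphism, up to a twist. In particular, the modular isomorphism problem has a positive answer for $G_K$.
\end{abstract}

\subjclass{11R32 (11F80; 11R34; 20C05; 20E18)}

\keywords{Anabelian geometry; Galois representations; modular isomorphism problem; completed group algebras}

\maketitle

\tableofcontents

\section*{Introduction}

Let $p$ be a prime and let $k=\FF_p$. If $G$ is a profinite group, we write $\Rep(G)$ for the category of finite dimensional $k$-vector spaces with a continuous action of $G$. Let $K$ be a number field and let $G_K=\Gal(\Kalg/K)$. The group $G_K$ determines $K$, by the theorem of Neukirch and Uchida \cite{N69,U76}, and Tannaka duality recovers $G_K$ from $\Rep(G_K)$ together with its tensor product and its forgetful functor. Without these two structures, we are left with a category of modules over the ring $k\dcroc{G_K}$. Does this category still remember the field? We prove that it does, whatever the prime $p$.

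\begin{enonce*}{Theorem A}
If $K$ and $L$ are number fields such that the categories $\Rep(G_K)$ and $\Rep(G_L)$ are equivalent, then $K \simeq L$. More precisely, every equivalence is isomorphic to the one given by a unique field isomorphism, followed by the twist by a unique character.
\end{enonce*}

The objects of $\Rep(G_K)$ are the constructible \'etale sheaves of $k$-vector spaces on $\operatorname{Spec} K$. Theorem A is thus an \'etale counterpart of Gabriel's reconstruction of a noetherian scheme from its coherent sheaves \cite{G62}. It also has a derived version (theorem \ref{derived}), in the spirit of Bondal and Orlov's \cite{BO01}.

The Neukirch--Uchida theorem has been refined in many ways. One can replace $G_K$ by a $3$-step solvable quotient (Sa\"{\i}di and Tamagawa, \cite{ST22}), by a pro-$\ell$-by-cyclotomic quotient (Karshon and Shusterman, \cite{KS26}), or by its group of characters together with their $L$-functions (Cornelissen, de Smit, Li, Marcolli and Smit, \cite{CS19}). In all these results, a group law is part of the data. Asking whether a group law can be recovered from the group algebra over $k$ is the modular isomorphism problem. The answer is negative in general, even for finite $2$-groups (Garc\'{\i}a-Lucas, Margolis and del R\'{\i}o, \cite{GMR22}). Positive results are known under stronger hypotheses: a finite $p$-group is determined by its group ring over $\ZZ_p$ (Roggenkamp and Scott, \cite{RS87}), and a pro-$p$ group by the augmented $E_2$-algebra of its cochains (theorem 7.18 of \cite{X26}).

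We obtain theorem A by settling this problem for $G_K$. The second group may be any profinite group, and the two algebras need only be Morita equivalent.

\begin{enonce*}{Theorem B}
Let $K$ be a number field and let $H$ be a profinite group. If $\Phi : \Rep(H) \to \Rep(G_K)$ is an equivalence of categories, then there are an isomorphism of profinite groups $f : G_K \to H$ and a character $\chi : G_K \to k^\times$ such that $\Phi \simeq \chi \otimes f^*$.

In particular, if the topological rings $k\dcroc{H}$ and $k\dcroc{G_K}$ are isomorphic, then $H \simeq G_K$.
\end{enonce*}

I am not aware of an earlier discussion of this case of the problem. The answer depends on arithmetic: all global fields of characteristic $p$ have the same category of representations (proposition \ref{charp}).

The proof has three steps. We first extract from $\Ext^2$ a functor which is a direct sum over the finite places of $K$. This is a linear version of Neukirch's idea of detecting places through Brauer groups \cite{N69}. Next, Tate's local Euler characteristic formula and Chebotarev's theorem show that $\Phi$ matches the large finite quotients of $G_K$ with finite quotients of $H$. Finally, we recover the tensor product from Kummer extensions. This last step uses the bimodule $I/I^2$ attached to a normal subgroup, as in Whitcomb's \cite{W68}, and the triviality of symmetric twists, which is familiar from \cite{DM82} and \cite{EG01}.

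\section{Galois cohomology}
\label{cohsec}

Our reference for this section is \cite{NSW}. For any profinite group $H$, the Yoneda groups $\Ext^i(V,W)$ of $\Rep(H)$ are the groups $H^i(H,\Hom_k(V,W))$, and the Yoneda product is the cup product, up to sign. We write $X^\vee$ for the dual of a $k$-vector space $X$.

Let $K$ be a number field and let $G=G_K$. If $V \in \Rep(G)$, let $V(1)=V \otimes \mu_p$. For each place $v$ of $K$, we choose a place of $\Kalg$ above $v$, with decomposition group $G_v$. We use the following results, in which $V,W \in \Rep(G)$.

\begin{enumerate}
\item[(a)] If $v$ is finite and $Z \in \Rep(G_v)$, the groups $H^i(G_v,Z)$ are finite and vanish for $i>2$. We have $\sum_i (-1)^i \dim H^i(G_v,Z) = -n_v \dim Z$, where $n_v=[K_v:\QQ_p]$ if $v \mid p$ and $n_v=0$ otherwise. The dual of $\Ext^2_{G_v}(V,W)$ is
\[ E_v(V,W) = \Hom_{G_v}(W,V(1)). \]
See 7.1.8, 7.3.1 and 7.2.6 of \cite{NSW}.
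\item[(b)] Let $P(V,W)$ be the product of the $E_v(V,W)$ for $v$ finite and of the Tate groups $\widehat{H}^0(G_v,\Hom_k(W,V(1)))$ for $v$ infinite. The Poitou--Tate sequence (8.6.10 of ibid.) contains a functorial exact sequence
\[ \Hom_G(W,V(1)) \to P(V,W) \to \Ext^2(V,W)^\vee \to \Ext^1(W,V(1)), \]
whose middle map is dual to the restriction maps. It also shows that if $M$ is a number field containing $\mu_p$, then $M^\times/p$ is its own orthogonal in the restricted product of the $M_u^\times/p$, for the sum of the Hilbert symbols $(\cdot,\cdot)_u$, which we view as $k$-valued.
\item[(c)] The decomposition groups of two distinct finite places of $\Kalg$ have trivial intersection (12.1.3 of ibid.).
\item[(d)] If $M_1$ and $M_2$ are finite Galois extensions of a number field, and if every finite place that splits completely in $M_1$ does so in $M_2$, then $M_2 \subset M_1$. This follows from Chebotarev's theorem.
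\end{enumerate}

\begin{lemm}
\label{kummer}
Let $N$ be an open normal subgroup of $G$ acting trivially on $\mu_p$, and let $Q=G/N$. For all $r \geq 1$, there is an open normal subgroup $N_1 \subset N$ of $G$ such that $N/N_1 \simeq k[Q]^r$ as a $Q$-module. Moreover, $H^1(G,Z)$ is infinite for every nonzero $Z \in \Rep(G)$.
\end{lemm}

\begin{proof}
Let $M=\Kalg^N$. Take distinct finite places $v_1,\hdots,v_r$ of $K$ that split completely in $M$, and a place $u_i$ of $M$ above each $v_i$. Choose $a_i \in M^\times$ of valuation $1$ at $u_i$, and of valuation $0$ at the other places above $v_1,\hdots,v_r$. The conjugates of the $a_i$ are linearly independent in $M^\times/p$, so they span a free $k[Q]$-module of rank $r$. The Galois group over $M$ of the corresponding Kummer extension is $\Hom(k[Q]^r,\mu_p) \simeq k[Q]^r$.

Given $Z$, choose $N$ acting trivially on it. The group $\Hom_Q(N,Z)$ contains $Z^r$ for every $r$. The second claim follows from the exact sequence $H^1(G,Z) \to \Hom_Q(N,Z) \to H^2(Q,Z)$, whose last term is finite.
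\end{proof}

\begin{lemm}
\label{hilbert}
Let $M$ be a totally imaginary number field containing $\mu_p$, and take $c_u \in k$ for each finite place $u$ of $M$. If the bilinear form $\sum_u c_u \cdot (a,b)_u$ on $M^\times/p$ has finite rank, then all but finitely many of the $c_u$ are equal.
\end{lemm}

\begin{proof}
The left kernel $R$ of the form has finite codimension, hence is nontrivial. Let $a \neq 1$ be in $R$. The family $(a^{c_u})_u$ is orthogonal to $M^\times/p$, so by (b) it comes from some $a' \in M^\times/p$. This element is a local $p$-th power wherever $a$ is one. By (d) and Kummer theory, $a'=a^{e(a)}$ for some $e(a) \in k$. Therefore $c_u=e(a)$ whenever $a$ is not a $p$-th power in $M_u$.

A group is never the union of two proper subgroups. By Chebotarev's theorem, two nontrivial elements of $R$ are thus both nontrivial in some $M_u^\times/p$, so that $e(a)=e$ does not depend on $a$. If $S$ is a finite set of places with $c_u \neq e$, then $R$ is in the kernel of $M^\times/p \to \prod_{u \in S} M_u^\times/p$. This map is onto by weak approximation, so $|S|$ is at most the codimension of $R$.
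\end{proof}

\section{Places and extension groups}
\label{placesec}

Let $H$ be a profinite group. We attach to $\Rep(H)$ a functor that depends only on the underlying category. Let $D(V,W)=\Ext^2(V,W)^\vee$. It is covariant in $V$ and contravariant in $W$. We say that $\lambda \in D(V,W)$ is \emph{of finite rank} if, for every object $X$, the bilinear form
\[ \Ext^1(X,W) \times \Ext^1(V,X) \to k, \qquad (y,x) \mapsto \lambda(y \circ x) \]
has finite rank. We say that $\lambda$ is \emph{negligible} if its image in $D(V',W)$ is zero for some monomorphism $V \to V'$. Both conditions define $k$-linear subfunctors of $D$ (for the second one, use pushouts). Let $E(V,W)$ be the space of elements of finite rank, modulo those among them that are negligible.

Write $U$ for the trivial representation of $H$, and $[V,W]$ for the representation $\Hom_k(V,W)$.

\begin{lemm}
\label{internal}
Let $V,W \in \Rep(H)$.
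\begin{enumerate}
\item If $Z \to [V,W]$ is an epimorphism, there are a monomorphism $V \to V'$ and an epimorphism $W' \to W$ such that $[V',W] \to [V,W]$ and $[V,W'] \to [V,W]$ factor through $Z$.
\item The identification $\Ext^2(V,W)=\Ext^2(U,[V,W])$ induces a natural isomorphism $\iota : E(V,W) \to E(U,[V,W])$, which is the identity if $V=U$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $Q$ be a finite quotient of $H$ through which it acts on $V$, $W$ and $Z$. Take $V'=V \otimes k[Q]$ and $W'=W \otimes k[Q]$. The $k[Q]$-modules $[V',W]$ and $[V,W']$ are free, which proves (1).

For (2), it is enough to express the two conditions on $\lambda \in H^2(H,[V,W])^\vee$ in terms of the object $[V,W]$ alone. By (1), $\lambda$ is negligible if and only if it vanishes on the image of $H^2(H,Z)$ for some epimorphism $Z \to [V,W]$. Next, any pairing $B \otimes C \to [V,W]$ factors, through maps $B \to [X,W]$ and $C \to [V,X]$, via the composition pairing for $X=C \otimes V$. Hence $\lambda$ is of finite rank if and only if, for every such pairing, the form that $\lambda$ induces on $H^1(H,B) \times H^1(H,C)$ has finite rank.
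\end{proof}

In the rest of this section, we compute $E$ for the category $\Rep(G)$. From now on, the letters $v$ and $w$ denote finite places of $K$. We view a family $(\lambda_v) \in \prod_v E_v(V,W)$ as an element of $P(V,W)$ whose components at infinity are zero.

\begin{lemm}
\label{support}
If the image $\lambda \in D(V,W)$ of such a family $(\lambda_v)$ is of finite rank, then there exists $h \in \Hom_G(W,V(1))$ such that $\lambda_v=h$ for all but finitely many $v$.
\end{lemm}

\begin{proof}
Let $M/K$ be a totally imaginary finite Galois extension such that $N=G_M$ acts trivially on $V$, $W$ and $\mu_p$, and fix an isomorphism $\mu_p \simeq k$. If a place $u$ of $M$ is the image under $g \in G$ of the chosen place above $v$, let $\lambda_u = g \lambda_v \in \Hom_k(W,V(1))$. This is well defined, and $\lambda_{gu}=g\lambda_u$ for all $g$ and $u$.

Take $X=k[G/N]$. By Shapiro's lemma, $\Ext^1(V,X)=H^1(N,V^\vee)$ and $\Ext^1(X,W)=H^1(N,W)$. The identity of $X$ is the sum of the conjugates of the projection onto the trivial coset. By the projection formula, the Yoneda product therefore becomes the corestriction of the cup product. Let $\xi \in V^\vee$, $\eta \in W$ and $a,b \in M^\times/p = H^1(N,k)$. Since corestriction preserves local invariants, the double coset formula gives, up to sign,
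\[ \lambda \big( (b \otimes \eta) \circ (a \otimes \xi) \big) = \sum_u \xi(\lambda_u(\eta)) \cdot (a,b)_u. \]
Apply lemma \ref{hilbert}, with $\xi$ and $\eta$ running through bases. There is an $h \in \Hom_k(W,V(1))$ such that $\lambda_u=h$ for almost all $u$. It is fixed by $G$ because $\lambda_{gu}=g\lambda_u$.
\end{proof}

\begin{theo}
\label{places}
The maps $E_v \to D$ induce an isomorphism of functors $\bigoplus_v E_v \to E$.
\end{theo}

\begin{proof}
An element of $E_v(V,W)$ is of finite rank, since the associated forms factor through the finite groups $\Ext^1_{G_v}$. So the map is well defined.

Suppose that a finitely supported family $(\lambda_v)$ maps to zero in $D(V,W)$. By (b), it comes from an element of $\Hom_G(W,V(1))$. This element is zero, as one sees at a place outside the support. Hence $\bigoplus_v E_v \to D$ is injective. Since $E_v(\cdot,W)$ preserves monomorphisms, $\bigoplus_v E_v \to E$ is injective as well.

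Now take $\lambda \in D(V,W)$ of finite rank. Let $N$ be an open normal subgroup of $G$, with totally imaginary fixed field, on which the image of $\lambda$ in $\Ext^1(W,V(1))$ restricts to zero. Embed $V$ in $V'=V \otimes k[G/N]$, and let $\lambda' \in D(V',W)$ be the image of $\lambda$. By Shapiro's lemma, $\lambda'$ maps to zero in $\Ext^1(W,V'(1))$. The factors at infinity of $P(V',W)$ vanish, because $V'$ is free over the archimedean decomposition groups. By (b), $\lambda'$ comes from a family $(\lambda_v) \in \prod_v E_v(V',W)$. After subtracting the element $h$ of lemma \ref{support}, we may assume that this family is finitely supported.

The image of $\lambda'$ in $D(V'/V,W)$ is zero. By the injectivity proved above, each $\lambda_v$ maps to zero in $E_v(V'/V,W)$, and hence belongs to $E_v(V,W)$. The element $\lambda - \sum_v \lambda_v$ of $D(V,W)$ is killed by $V \to V'$, so it is negligible.
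\end{proof}

The decomposition of theorem \ref{places} is respected by all endomorphisms of $E$.

\begin{prop}
\label{endos}
Let $t : E_v \to E_w$ be a natural transformation. If $v \neq w$, then $t=0$. If $v=w$, there is a central element $z \in k\dcroc{G_v}$ such that $t(h)=z \circ h$ for all $V$, $W$ and $h \in \Hom_{G_v}(W,V(1))$.
\end{prop}

\begin{proof}
We rename $V(1)$ as $V$. The group $G \times G$ acts on $\Hom_k(W,V)$ by $(g_1,g_2) \cdot h = g_1 h g_2^{-1}$. We embed $G_v$ and $G_w$ diagonally in $G \times G$.

Let $Q$ be a finite quotient of $G$, let $S$ be the image of $G_v$ in $Q \times Q$, and let $\nu = \sum_{s \in S} s$. If $V=W=k[Q]$, then $\Hom_k(W,V)=k[Q \times Q]$, the endomorphisms of $V$ and $W$ act by right multiplication, and $\Hom_{G_v}(W,V)=\nu \cdot k[Q \times Q]$. The map $t$ is right $k[Q \times Q]$-linear, so $t(\nu)$ is right invariant under $S$. There is thus a unique $\mu_Q \in k[(Q \times Q)/S]$ such that $t(h)=\mu_Q \cdot h$ for all $h$. By naturality, this formula holds for all $V,W \in \Rep(Q)$, since $V$ embeds in a free module and $W$ is a quotient of one. By uniqueness, the $\mu_Q$ are compatible. They define a $k$-valued measure $\mu$ on $Y=(G \times G)/G_v$, and $\mu$ is invariant under $G_w$ because $t$ takes its values in $E_w$.

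Let $Y_0=(G_v \times G_v)/G_v$ if $v=w$, and $Y_0=\emptyset$ otherwise. The stabilizer in $G_w$ of the class of $(g_1,g_2)$ is contained in $G_w \cap g_1 G_v g_1^{-1} \cap g_2 G_v g_2^{-1}$. By (c), $G_w$ acts freely on $Y \setminus Y_0$.

Let $\Omega$ be a compact open subset of $Y \setminus Y_0$. Its stabilizer $T$ in $G_w$ is open. Since $G_w$ surjects onto $\ZZ_p$, the group $T$ has an open normal subgroup $T_1$ of index $p$. The group $T/T_1$ acts freely on the profinite set $T_1 \backslash \Omega$, so it has a compact open fundamental domain. Hence $\Omega$ is the disjoint union of $p$ translates of a compact open set, and $\mu(\Omega)=0$. It follows that $\mu$ is supported on $Y_0$. If $v=w$, the map $g \mapsto (g,1)$ identifies $Y_0$ with $G_v$, on which $G_v$ acts by conjugation. An invariant measure on $Y_0$ is then a central element of $k\dcroc{G_v}$.
\end{proof}

\section{Group algebras}
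\label{algsec}

This section is about finite groups. If $B$ is a normal subgroup of a finite group $\Gamma$, let $I_B$ be the kernel of $k[\Gamma] \to k[\Gamma/B]$.

\begin{prop}
\label{twist}
Let $\varphi : k[\Gamma] \to k[\Gamma']$ be an isomorphism of augmented algebras. Let $A$ be an elementary abelian normal $p$-subgroup of $\Gamma$, which is free of rank $2$ over $k[Q]$, where $Q=\Gamma/A$. Assume that for every $k[Q]$-submodule $B$ of $A$, there is a normal subgroup $B'$ of $\Gamma'$ such that $\varphi(I_B)=I_{B'}$. Let $Q'=\Gamma'/A'$.

Then the induced map $k[Q] \to k[Q']$ is given by a group isomorphism $Q \to Q'$, followed by conjugation by a unit.
\end{prop}

\begin{proof}
Comparing dimensions gives $|Q|=|Q'|$ and $|A|=|A'|$. The ideal $I_{A'}$ is nilpotent, so $A'$ is a $p$-group. The dimension of $I_{A'}/I_{A'}^2$ is $|Q'|$ times the minimal number of generators of $A'$, and likewise for $A$. Hence $A'$ is elementary abelian.

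We use $\varphi$ to identify $k[Q]$ with $k[Q']$, and call this algebra $R$. It has two coproducts $\Delta$ and $\Delta'$, with the same counit $\eps$. The graded ring of $k[\Gamma]$ for the $I_A$-adic filtration is $\gr k[A] \otimes R$, with product $(a \otimes g)(b \otimes h) = a \, g(b) \otimes gh$ for $g,h \in Q$. Its part of degree $1$ is $A \otimes R$, on which $R$ acts on the left through $\Delta$, and on the right through the second factor. The same holds for $\Gamma'$, with $\Delta'$. So $\varphi$ induces an isomorphism of bimodules $\theta : A \otimes R \to A' \otimes R$, which maps $B \otimes R$ onto $B' \otimes R$ for every $B$.

Tensoring $\theta$ on the right with $\eps$ gives an isomorphism of $R$-modules $A \to A'$, which maps $B$ to $B'$. We use it to identify $A'$ with $A=R \oplus R$. The map $\theta$ now preserves $B \otimes R$ for every submodule $B$. Taking for $B$ the two factors and the graphs $\{(x,xr) : x \in R\}$ with $r \in R$, we see that $\theta$ acts on both copies of $R \otimes R$ by the same right $R \otimes R$-linear map. This map is left multiplication by a unit $J \in R \otimes R$, and we have
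\begin{equation}
\label{intertwine}
(\Id \otimes \eps)(J)=1, \qquad J \cdot \Delta(r) = \Delta'(r) \cdot J \quad \text{for all $r \in R$}.
\end{equation}

Write $A'=A_1 \oplus A_2$ for the two factors. The ring $\gr k[A']=\gr k[A_1] \otimes \gr k[A_2]$ is commutative, and the part of degree $2$ of $\gr k[\Gamma']$ contains $A_1 \otimes A_2 \otimes R = R^{\otimes 3}$. Let $e_1,e_2$ be the basis of $A$. The product $\theta(e_1 \otimes 1) \cdot \theta(e_2 \otimes 1)$ is
\[ T = (\Id \otimes \Delta')(J) \cdot (1 \otimes J) \in R^{\otimes 3}, \]
and the product in the other order is $T$ with its first two factors exchanged. Since $e_1 \otimes 1$ and $e_2 \otimes 1$ commute in $\gr k[\Gamma]$, the tensor $T$ is fixed by the transposition $(12)$. Applying $\Id \otimes \Id \otimes \eps$ shows that $J$ is symmetric. Hence $T$ is also fixed by $(23)$, and therefore by $(13)$. This last invariance reads
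\begin{equation}
\label{cocycle}
(\Id \otimes \Delta')(J) \cdot (1 \otimes J) = (\Delta' \otimes \Id)(J) \cdot (J \otimes 1).
\end{equation}

By \eqref{cocycle}, the map $r \mapsto \Delta'(r)J$ makes $R$ into a cocommutative coalgebra with counit $\eps$. Its dual is a nonzero finite commutative $k$-algebra, so it has a point over $\overline{k}$. In other words, there is an $x \in R \otimes \overline{k}$ with $\eps(x)=1$ and $\Delta'(x)J = x \otimes x$. Let $\rho>0$ be the rank of left multiplication by $x$. Since $R \otimes R$ is a free $R$-module of rank $|Q|$ through $\Delta'$, we have $|Q| \rho = \rho^2$, so that $x$ is a unit.

If $g \in Q$, then \eqref{intertwine} gives $\Delta'(xgx^{-1}) = xgx^{-1} \otimes xgx^{-1}$, so $f(g)=xgx^{-1}$ belongs to $Q'$. The map $f : Q \to Q'$ is an injective homomorphism, hence an isomorphism. The two $(k[Q],R)$-bimodule structures on $R$, in which $g$ acts by $g$ and by $f(g)$, are isomorphic over $\overline{k}$. By the Noether--Deuring theorem they are isomorphic over $k$. An isomorphism is left multiplication by a unit $y \in R$, and $g=y^{-1}f(g)y$ for all $g \in Q$.
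\end{proof}

\section{Rigidity and reconstruction}
\label{mainsec}

Let $\Phi : \Rep(H) \to \Rep(G)$ be an equivalence, where $G=G_K$. It is automatically exact and $k$-linear, and we use it to identify the two categories. The notations $\dim V$, $V(1)$ and $\Hom_{G_v}$ refer to an object as a representation of $G$. The notations $\dim_H V$, $U$ and $[V,W]$ refer to $H$. In particular, nothing is known yet about the action of $G$ on $[V,W]$.

\begin{lemm}
\label{compare}
There are central elements $z_{v,w} \in k\dcroc{G_w}$, indexed by the pairs of finite places, such that the $G_w$-modules $V_{v,w}=z_{v,w} \cdot V(1)$ have the following properties.
\begin{enumerate}
\item For all $V$ and $w$, we have $V(1)=\bigoplus_v V_{v,w}$. The element $z_{v,v}$ acts as the identity on $U(1)$.
\item For all $V$ and $v$, the modules $V_{v,w}$ vanish for almost all $w$, and there is an isomorphism
\[ \Hom_{G_v}([V,W],U(1)) \simeq \bigoplus_w \Hom_{G_w}(W,V_{v,w}), \]
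which is natural in $W$.
\end{enumerate}
\end{lemm}

\begin{proof}
The functor $E$ is the same for $G$ and for $H$, so both lemma \ref{internal} and theorem \ref{places} apply to it. Let $\pi_v$ be the projection of $E$ onto $E_v$. Then $\pi'_v=\iota^{-1} \pi_v \iota$ is a natural endomorphism of $E$. By proposition \ref{endos}, it preserves each $E_w$ and acts on it through a central element $z_{v,w}$.

The $\pi'_v$ are the projections of a direct sum decomposition. Applying them to the identity map in $E_w(V,V(1))$ gives the decomposition of $V(1)$. If $V=U$, then $\pi'_v=\pi_v$, which gives the rest of (1). The isomorphism in (2) is obtained by computing the image of $\pi'_v$ in two ways. Its left hand side is finite, and taking $W=V(1)$ shows that almost all the $V_{v,w}$ are zero.
\end{proof}

\begin{prop}
\label{dims}
We have $\dim V = \dim_H V$ for every object $V$.
\end{prop}

\begin{proof}
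Fix $V$ and $v$, and consider the two contravariant $\delta$-functors
\[ W \mapsto \Ext^i_{G_v}([V,W],U(1)) \quad \text{and} \quad W \mapsto \bigoplus_w \Ext^i_{G_w}(W,V_{v,w}). \]
Let $i>0$, $X \in \Rep(G)$ and $Z \in \Rep(G_w)$. The finite group $\Ext^i_{G_w}(X,Z)$ restricts to zero on $N \cap G_w$ for some open normal subgroup $N$ of $G$, so it is killed by the epimorphism $X \otimes k[G/N] \to X$. Hence the second $\delta$-functor is effaceable. So is the first one, by the same remark for $X=[V,W]$ and lemma \ref{internal} (1). Both are therefore universal (proposition 2.2.1 of \cite{Gr57}). They agree in degree $0$ by lemma \ref{compare}, so they agree in all degrees.

Taking Euler characteristics and using (a), we get
\[ n_v \cdot \dim [V,W] \cdot \dim U = \sum_w n_w \cdot \dim W \cdot \dim V_{v,w}. \]
We now sum over $v$. Since $\sum_v \dim V_{v,w}=\dim V$ and $\sum_v n_v=[K:\QQ]$ is nonzero, this gives
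\[ \dim [V,W] \cdot \dim U = \dim V \cdot \dim W. \]
Take for $W$ the regular representation of a finite quotient of $H$ through which it acts on $V$. Then $[V,W]$ is a sum of $\dim_H V$ copies of $W$, so $\dim V = \dim U \cdot \dim_H V$. The case of the trivial representation of $G$ shows that $\dim U=1$.
\end{proof}

In particular, $U$ is a character $\chi$ of $G$. We replace $\Phi$ by $\chi^{-1} \otimes \Phi$, so that $G$ acts trivially on $U$. Let $\mathcal{N}$ be the set of open normal subgroups of $G$ that act trivially on $\mu_p$.

\begin{prop}
\label{quotients}
For each $N \in \mathcal{N}$, there is a unique open normal subgroup $N'$ of $H$ such that $\Rep(G/N)=\Rep(H/N')$.
\end{prop}

\begin{proof}
Let $V,W \in \Rep(G/N)$, and let $v$ be a place that splits completely in $\Kalg^N$. The group $G_v$ acts trivially on $W$, $V(1)$ and $U(1)$. The element $z_{v,v}$ acts on trivial $G_v$-modules through its augmentation, which is $1$ by lemma \ref{compare} (1). Hence $V_{v,v}=V(1)$. By lemma \ref{compare} (2) and proposition \ref{dims},
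\[ \dim \Hom_{G_v}([V,W],U(1)) \geq \dim V \cdot \dim W = \dim [V,W]. \]
So $G_v$ acts trivially on $[V,W]$. This holds for all such $v$, and (d) implies that $[V,W] \in \Rep(G/N)$.

Since $\Rep(G/N)$ contains $U$, it is therefore stable under the duals and tensor products of $\Rep(H)$. It is also stable under sums and subquotients. Let $N'$ be the kernel of the action of $H$ on the object $k[G/N]$. Clearly $\Rep(G/N) \subset \Rep(H/N')$. Conversely, every representation of the finite group $H/N'$ is obtained from a faithful one by these four operations (see the proof of proposition 2.20 of \cite{DM82}). Uniqueness is clear.
\end{proof}

We can now prove theorem B.

\begin{theo}
\label{thB}
If $\Phi : \Rep(H) \to \Rep(G)$ is an equivalence that sends the trivial representation to the trivial representation, then $\Phi \simeq f^*$ for some isomorphism $f : G \to H$.
\end{theo}

\begin{proof}
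The map $N \mapsto N'$ preserves inclusions. The groups $N'$ are cofinal among the open subgroups of $H$, since every object belongs to some $\Rep(G/N)$.

Fix $N \in \mathcal{N}$. By lemma \ref{kummer}, there is an $N_1 \subset N$ in $\mathcal{N}$ such that $A=N/N_1$ is a free $k[G/N]$-module of rank $2$. Let $\Gamma=G/N_1$ and $\Gamma'=H/N_1'$. The two forgetful functors on $\Rep(\Gamma)=\Rep(\Gamma')$ are represented by projective objects. By proposition \ref{dims}, they have the same dimension on each simple object. These two projective objects are thus isomorphic, and so are the two functors. Taking endomorphism rings, we see that $\Phi$ is induced on $\Rep(\Gamma')$ by an isomorphism of algebras $\varphi : k[\Gamma] \to k[\Gamma']$. It preserves the augmentations, since $\Phi$ preserves the trivial representation.

If $B$ is a submodule of $A$, its inverse image in $G$ belongs to $\mathcal{N}$, and $I_B$ is the annihilator of the objects of $\Rep(\Gamma/B)$. By proposition \ref{quotients}, the hypothesis of proposition \ref{twist} is satisfied, with $Q=G/N$ and $Q'=H/N'$.

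Let $X_N$ be the set of pairs consisting of an isomorphism $f_N : G/N \to H/N'$ and an isomorphism between $f_N^*$ and the restriction of $\Phi$ to $\Rep(H/N')$. This set is finite, and it is nonempty by proposition \ref{twist}. Let $N_2 \subset N$ be in $\mathcal{N}$, and take an element of $X_{N_2}$. The functor $f_{N_2}^*$ maps $\Rep(H/N')$ onto $\Rep(G/N)$, so that $f_{N_2}(N/N_2)=N'/N_2'$. This defines a restriction map $X_{N_2} \to X_N$. The inverse limit of the $X_N$ is nonempty, and any of its elements gives an isomorphism $f : G \to H$ with $\Phi \simeq f^*$.
\end{proof}

The last assertion of theorem B follows, because $\Rep(H)$ is the category of finite discrete $k\dcroc{H}$-modules. It remains to deduce theorem A.

\begin{theo}
\label{thA}
If $K$ and $L$ are number fields, every equivalence $\Phi : \Rep(G_L) \to \Rep(G_K)$ is isomorphic to $\chi \otimes \sigma_*$, for a unique field isomorphism $\sigma : L \to K$ and a unique character $\chi : G_K \to k^\times$.
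\end{theo}

\begin{proof}
By theorem B, we have $\Phi \simeq \chi \otimes f^*$, and $\chi$ must be the image of the trivial representation. By the Neukirch--Uchida theorem (12.2.1 of \cite{NSW}), $f$ is induced by an isomorphism $\overline{L} \to \Kalg$ that maps $L$ onto $K$. This gives $\sigma$.

For uniqueness, let $\sigma \neq 1$ be an automorphism of $K$. It moves some finite place $v$. Let $M/K$ be a quadratic extension that is ramified at $v$ and split at $\sigma v$, and let $V=k[\Gal(M/K)]$. Then $\sigma_* V$ is ramified at $\sigma v$ and $V$ is not, so $\sigma_*$ is not isomorphic to the identity.
\end{proof}

\section{Complements and open questions}
\label{compsec}

\subsection{Derived categories}

The abelian category $\Rep(G_K)$ can itself be recovered from its bounded derived category.

\begin{theo}
\label{derived}
Let $K$ be a number field and let $H$ be a profinite group. If the triangulated categories $D^b(\Rep(H))$ and $D^b(\Rep(G_K))$ are equivalent, then $H \simeq G_K$. In particular, $D^b(\Rep(G_K))$ determines $K$ among number fields.
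\end{theo}

\begin{proof}
Let $X \in D^b(\Rep(G_K))$ be nonzero, with cohomology objects $X^n$. Let $a$ and $b$ be the smallest and the largest $n$ such that $X^n \neq 0$. In the spectral sequence
\[ \bigoplus_n \Ext^i(X^n,X^{n+j}) \Rightarrow \Hom(X,X[i+j]), \]
the terms with $i<0$ or $j<a-b$ vanish. The term $\Ext^1(X^b,X^a)$ therefore survives, and it is infinite by lemma \ref{kummer}. So if $\Hom(X,X[m])$ is finite for all $m \leq 0$, then $a=b$.

The objects of $\Rep(H)$ have this finiteness property, so the equivalence sends them to shifts of objects of $\Rep(G_K)$. Considering direct sums shows that the shift is always the same, and we may assume that it is zero. Two bounded $t$-structures whose hearts are contained one in the other are equal. We get an equivalence $\Rep(H) \to \Rep(G_K)$, to which theorem B applies.
\end{proof}

\subsection{Function fields of characteristic $p$}

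A global function field is determined by its absolute Galois group \cite{U77}. In characteristic $p$, the category of representations forgets the field entirely.

\begin{prop}
\label{charp}
If $K$ and $L$ are global fields of characteristic $p$, then $\Rep(G_K)$ and $\Rep(G_L)$ are equivalent.
\end{prop}

\begin{proof}
The category $\Rep(G_K)$ is that of the finite dimensional comodules over a basic coalgebra. This coalgebra is hereditary, since $G_K$ has $p$-cohomological dimension at most $1$, and its coradical is separable, since $k$ is perfect. By the main theorem of \cite{JLMS}, it is the cotensor coalgebra of a bicomodule over its coradical. The category is thus determined by the fields $\End(S)$ and the bimodules $\Ext^1(S,T)$, for $S$ and $T$ simple.

There are countably many simple objects, and every finite field $\FF_q$ of characteristic $p$ occurs infinitely often as $\End(S)$. For $q>2$, use cyclic extensions of degree $q-1$, and for $q=2$, use extensions with group $\operatorname{GL}_2(\FF_2)$. The ring $\End(S) \otimes \End(T)$ is a product of fields, and acts faithfully on $\Hom_k(S,T)$. The component of $\Ext^1(S,T)$ for each of these fields is therefore $H^1(G_K,Z)$ for some $Z \neq 0$. This group is countable. It is infinite by the proof of lemma \ref{kummer}, with Artin--Schreier theory and simple poles in place of Kummer theory and simple zeros. So the data that determine the category do not depend on $K$.
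\end{proof}

\subsection{Other fields}

The places above $p$ play an essential role only in proposition \ref{dims}, where their Euler characteristics measure the dimension of a representation. A global field of characteristic $\ell \neq p$ has no such places, and our method does not settle whether theorem B holds for it. One can ask the same question for finitely generated extensions of $\QQ$ of positive transcendence degree. In that case, is there an analogue of theorem \ref{places} for a higher $\Ext$ group, with valuations of higher rank in place of the finite places?

\end{document}
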